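\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Ten Martinis for single-band Hamiltonians]{Ten Martinis for Every\\ Single-Band Tight-Binding Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

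\begin{document}

\begin{abstract}
We prove that every genuinely two-dimensional magnetic Hamiltonian of finite range on $\ell^2(\Z^2)$ has Cantor spectrum for all but countably many values of the flux. The method also yields Cantor spectrum for the almost Mathieu operator on $\Z^d$, for almost every frequency vector and all large couplings.
\end{abstract}

\maketitle

\section{Introduction}

In 1981 Kac offered ten Martinis for a proof that the almost Mathieu operator (AMO)
\begin{equation}\label{eq:AMO}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+2\lambda\cos2\pi(\theta+n\Phi)\,\psi(n)
\end{equation}
has Cantor spectrum whenever $\lambda\ne0$ and $\Phi$ is irrational \cite{Simon}. Avila and Jitomirskaya \cite{AJ} supplied one, after partial results in \cite{BS,CEY,Puig}. The dry version, which asks that every permitted label belong to an open gap, is now settled as well; see \cite{AYZ} and, for the critical coupling, the accounts in \cite{BFL,GJY2}. For the unitary AMO, a magnetic quantum walk, Cedzich and Li \cite{CL} solved the dry problem for Diophantine frequencies and non-critical couplings. Borgnia, Faust and Li \cite{BFL} treated the remaining parameters.

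The AMO describes an electron with band function $2\cos x_1+2\lambda\cos x_2$ in a magnetic field. The physical prediction behind Kac's question, which goes back to Azbel \cite{Azbel}, does not depend on this particular band. One therefore wants to know whether Cantor spectrum occurs for \emph{every} two-dimensional band.

Much is known for Schr\"odinger operators with an analytic potential. Cantor spectrum has been proved in the regime of positive Lyapunov exponent \cite{GS,GJY2}, for operators of type I \cite{GJY1,LXZ,Ge}, and for typical potentials \cite{Typ1,Typ2}. The extended Harper model is treated in \cite{Han,EHM}. All these operators are of second order, either directly or after Aubry--Andr\'e duality. Beyond second order there is the semiclassical theory of Helffer and Sj\"ostrand \cite{HS}, which requires a fourfold symmetry and a flux with large partial quotients.

Less is known for several frequencies. For small analytic potentials, Cantor spectrum is generic \cite{Eliasson,PS}, and examples have been constructed \cite{HSY,HHSY}. To our knowledge it has not been proved for a prescribed potential, such as a sum of cosines, at all small couplings.

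The restriction to second order comes from the way gaps are opened. In Puig's argument \cite{Puig}, which \cite{CL} follows, a collapsed gap produces two decaying solutions at one energy, and the Wronskian forbids this. If the hopping has longer range in both lattice directions, or if the dual operator acts on $\Z^d$, two such solutions are no contradiction.

We prove Cantor spectrum for every two-dimensional band of finite range, at all but countably many fluxes. No assumption is made on couplings, symmetries or Lyapunov exponents. An interval in the spectrum forces a certain nonnegative function of the flux to vanish, and this function is very smooth. If its zeros accumulate at an irrational $\Phi_0$, then it is at most $e^{-cq^2}$ at good rational approximants $p/q$ of $\Phi_0$. On the other hand, the behaviour of the Bloch matrices at complex infinity bounds it from below by $e^{-o(q^2)}$. The same scheme applies to several frequencies.

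Several ingredients have precedents. Choi, Elliott and Yui \cite{CEY} compared a lower bound at rational flux with a modulus of continuity. Avila and Jitomirskaya \cite{AJ} observed that an interval in the spectrum improves this modulus. Our nonnegative function is modelled on Avila's stratification of the spectrum \cite{Avila}. The lower bound combines Herman's subharmonicity argument \cite{Herman} with the study of Bloch varieties at infinity, as in \cite{GKT}.

\section{The model and results}

Write $\ee(x)=e^{2\pi ix}$, $\T=\R/\Z$ and $k\wedge l=k_1l_2-k_2l_1$. For a flux $\Phi\in\R$, the magnetic translations on $\ell^2(\Z^2)$ are $T_k\delta_n=e^{\pi i\Phi\,k\wedge n}\delta_{n+k}$. They are unitary and satisfy
\begin{equation}\label{eq:weyl}
T_kT_l=e^{\pi i\Phi\,k\wedge l}\,T_{k+l},\qquad k,l\in\Z^2.
\end{equation}
A \emph{symbol} is a finitely supported family $h=(h_k)_{k\in\Z^2}$ of complex numbers with $h_{-k}=\overline{h_k}$. The magnetic Hamiltonian with band function $\sum_kh_ke^{ik\cdot x}$ is
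\[
H_{h,\Phi}=\sum_kh_kT_k,
\]
and we denote its spectrum by $\Sigma_{h,\Phi}$. The relations \eqref{eq:weyl} are also satisfied on $\ell^2(\Z)$ by
\begin{equation}\label{eq:1d}
(T_k\psi)(n)=\ee\bigl(k_2(\theta+(n+k_1/2)\Phi)\bigr)\,\psi(n+k_1).
\end{equation}
For irrational $\Phi$ the $C^*$-algebra defined by \eqref{eq:weyl} is simple, so both representations give the same spectra. In the form \eqref{eq:1d} our class contains the AMO, the extended Harper model, and all operators
\begin{equation}\label{eq:longrange}
(H\psi)(n)=\sum_{0<|j|\le m}a_j\psi(n+j)+v(\theta+n\Phi)\psi(n),\qquad a_{-j}=\overline{a_j},\quad a_m\neq0,
\end{equation}
where $v$ is a nonconstant real trigonometric polynomial.

The \emph{Newton polygon} of $h$ is the convex hull $\Delta$ of its support. We call $h$ \emph{two-dimensional} if $\Delta$ has interior. If it does not, then $H_{h,\Phi}$ is a function of a single translation, and $\Sigma_{h,\Phi}$ is connected for every $\Phi$. Our main result says that this is the only obstruction.

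\begin{theorem}\label{thm:main}
Let $h$ be any two-dimensional symbol. Then $\Sigma_{h,\Phi}$ is a Cantor set for all but countably many $\Phi\in\R$.
\end{theorem}

The exceptional set can be made independent of $h$ under an explicit condition. List the lattice points on an edge $\Gamma$ of $\Delta$ as $k,k+u,\dots,k+nu$, and put
\begin{equation}\label{eq:edge}
\pi_\Gamma(x)=\sum_{l=0}^nh_{k+lu}\,x^l,\qquad b_\Gamma=k\wedge u .
\end{equation}
The roots of $\pi_\Gamma$ are nonzero, and $b_\Gamma\neq0$ because $0$ is interior to $\Delta$. We call $h$ \emph{$\Phi$-nonresonant} if each $\pi_\Gamma$ has simple roots, and no quotient of two of its roots equals $\ee(a\Phi+b)$ with $a,b\in\Q$ and $a\ne0$. For \eqref{eq:longrange} the $\pi_\Gamma$ are binomials, so this holds for every irrational $\Phi$.

\begin{theorem}\label{thm:uniform}
There is a set $\cN\subset\R$ of Hausdorff dimension zero such that, for $\Phi\notin\cN$, the spectrum $\Sigma_{h,\Phi}$ is a Cantor set for every two-dimensional $\Phi$-nonresonant symbol $h$. In particular, for $\Phi\notin\cN$ all operators \eqref{eq:longrange} have Cantor spectrum.
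\end{theorem}

For $\Phi\in\R^d$ and a real trigonometric polynomial $v$ on $\T^d$, consider next
\begin{equation}\label{eq:multi}
(H_\theta\psi)(n)=\psi(n+1)+\psi(n-1)+v(\theta+n\Phi)\psi(n),\qquad n\in\Z .
\end{equation}
Let $L_{v,\Phi}(E)$ be its Lyapunov exponent, averaged over $\theta\in\T^d$.

\begin{theorem}\label{thm:multi}
There is a set $\cN_d\subset\R^d$ of Hausdorff dimension at most $d-1$ such that, for $\Phi\notin\cN_d$ and every nonconstant real trigonometric polynomial $v$, the function $L_{v,\Phi}$ does not vanish identically on any interval.
\end{theorem}

\begin{coro}\label{cor:Zd}
The following holds for all $\Phi\in\R^d$ outside a set of Hausdorff dimension at most $d-1$.
\begin{enumerate}
\item For every nonconstant real trigonometric polynomial $v$ there is $\lambda_0(v,\Phi)>0$ such that \eqref{eq:multi} with potential $\lambda v$ has Cantor spectrum whenever $0<|\lambda|<\lambda_0$.
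\item There is $\lambda_1(\Phi)$ such that the almost Mathieu operator on $\Z^d$,
\[
(H\psi)(n)=\sum_{|n'-n|=1}\psi(n')+2\lambda\cos2\pi(\theta+n\cdot\Phi)\,\psi(n),
\]
has Cantor spectrum whenever $|\lambda|>\lambda_1$.
\end{enumerate}
\end{coro}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item Rational fluxes are always exceptional in Theorem \ref{thm:main}. We do not know whether an irrational flux can be exceptional. In this respect the theorem falls short of what is known for the AMO.
\item No dry version holds in this generality. Already the potential $\cos4\pi\theta$ has no gaps with odd label.
\item With internal degrees of freedom Theorem \ref{thm:main} fails, since a direct summand may be one-dimensional. Theorem \ref{thm:uniform} does apply to some quantum walks. Let $U$ be a two-band magnetic walk of finite range with the chiral symmetry $\sigma_3U\sigma_3=U^*$. Then $U+U^*=H_{h_+,\Phi}\oplus H_{h_-,\Phi}$. If $\Phi\notin\cN$ and $h_\pm$ are two-dimensional and $\Phi$-nonresonant, the spectrum of $U$ is therefore nowhere dense.
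\item For $d\ge2$, the smallness in Corollary \ref{cor:Zd}(1) cannot be dropped. At large coupling the spectrum of \eqref{eq:multi} can be an interval \cite{GSV}.
\end{enumerate}
\end{remark}

\section{Preliminaries}

Positive constants $c,C$ may change from line to line. They never depend on a denominator $q$, a degree $n$, or an order of differentiation $j$.

Fix a two-dimensional Newton polygon $\Delta$. The symbols with this polygon form an open subset $\cS$ of a finite-dimensional real vector space. Relabeling $\Z^2$ by an element of $\mathrm{SL}(2,\Z)$ is a unitary equivalence that preserves the data \eqref{eq:edge}. Using $k\mapsto(k_1+Nk_2,\,k_1+(N+1)k_2)$ with $N$ large, we may assume:
\begin{equation}\label{eq:position}
\text{each of the two coordinates is injective on }\Delta\cap\Z^2 .
\end{equation}
Let $m_1,m_2\geq1$ be the maxima of the two coordinates on $\Delta$.

The functional $\tau(X)=\langle\delta_0,X\delta_0\rangle$ is a faithful trace on the algebra generated by the $T_k$. The density of states $\nu_{h,\Phi}$ is defined by $\int\varphi\,d\nu_{h,\Phi}=\tau(\varphi(H_{h,\Phi}))$, and its support is $\Sigma_{h,\Phi}$. The norm and the trace of a finite sum $X=\sum x_kT_k$ are continuous in $\Phi$ and the $x_k$ \cite{Elliott}. Hence invertibility is an open condition, and $\tau(\varphi(X))$ is continuous for self-adjoint $X$ and continuous $\varphi$. We also need the non-self-adjoint operators
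\[
H^y=\sum_kh_ke^{k_2y}T_k,\qquad y\in\R.
\]
In \eqref{eq:1d} they correspond to the complex phase $\theta-iy/2\pi$.

\subsection{Rational flux}

Let $\Phi=p/q$ in lowest terms. Let $t_k$ be the unitary $q\times q$ matrices by which \eqref{eq:1d}, with $\theta=0$, acts on $q$-periodic sequences. For $z,w\in\C^*$ put
\[
M(z,w)=\sum_kh_kz^{k_1}w^{k_2}t_k,\qquad P(E,z,w)=\det(E-M(z,w)).
\]
Multiplying $z$ or $w$ by a $q$-th root of unity amounts to conjugating $M$ by some $t_l$. Therefore $P$ depends only on $Z=z^q$ and $W=w^q$:
\begin{equation}\label{eq:P}
P=\sum_{k\in\Delta\cap\Z^2}c_k(E)Z^{k_1}W^{k_2},\qquad |c_k(E)|=|h_k|^q\ \text{ if $k$ is a vertex of }\Delta.
\end{equation}
By \eqref{eq:position}, for every $(E,z)$ there are exactly $2m_2$ roots $W\in\C^*$, counted with multiplicity. Define
\[
R_{h,p/q}(E;x,y)=\frac1q\int_{\T^2}\log\bigl|P(E,e^x\ee(\xi),e^y\ee(\theta))\bigr|\,d\xi\,d\theta ,
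\]
which is convex in $(x,y)$. The Mahler measure of a polynomial of bounded degree is comparable to its largest coefficient. Thus
\begin{equation}\label{eq:mahler}
R_{h,p/q}(E;x,y)=\max_{k\in\Delta\cap\Z^2}\Bigl(\frac1q\log|c_k(E)|+k_1x+k_2y\Bigr)+O(1/q).
\end{equation}

\subsection{Cocycle dynamics}

For an analytic $A:\T\to\mathrm{GL}(n,\C)$, let $\gamma_1\ge\dots\ge\gamma_n$ be the Lyapunov exponents of the cocycle $(\Phi,A)$, averaged over the phase. Put $L^j=\gamma_1+\dots+\gamma_j$ and $L^0=0$.

\begin{theorem}[Avila--Jitomirskaya--Sadel \cite{AJS}]\label{thm:AJS}
Let $\Phi$ be irrational.
\begin{enumerate}
\item As a function of a real frequency and an analytic cocycle, $L^j$ is continuous at $(\Phi,A)$.
\item If $\gamma_j>\gamma_{j+1}$ and $t\mapsto L^j(\Phi,A(\cdot+it))$ is affine near $0$, then $(\Phi,A)$ is $j$-dominated. In particular, there is a continuous invariant splitting into two bundles, which carry the first $j$ and the last $n-j$ exponents.
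\end{enumerate}
\end{theorem}

We also use that, over an irrational rotation, the top exponent of a continuous cocycle bounds its growth uniformly in the phase \cite{Furman}.

\begin{lemma}\label{lem:R}
For irrational $\Phi$, the limit $R_{h,\Phi}=\lim_{p/q\to\Phi}R_{h,p/q}$ exists pointwise and is finite. It has the following properties, the last of which holds for rational $\Phi$ too.
\begin{enumerate}
\item $R_{h,\Phi}(E;x,y)=\max_{k\in\Delta\cap\Z^2}(\psi_k(E)+k_1x+k_2y)$ for some $\psi_k(E)\in[-\infty,\infty)$.
\item If $R_{h,\Phi}(E;\cdot,\cdot)$ is affine near $(0,y)$, then $H^y-E$ is invertible.
\item $R_{h,\Phi}(E;0,0)=\int\log|E-E'|\,d\nu_{h,\Phi}(E')$. If $X=H^y-E$ is invertible, then $R_{h,\Phi}(E;0,y)=\frac12\tau(\log X^*X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the representation \eqref{eq:1d}, the equation $H^y\psi=E\psi$ has order $2m_1$. By \eqref{eq:position} its two extreme coefficients are nonzero multiples of exponentials. Its companion matrix is therefore invertible and entire in $(E,\theta)$.

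At flux $p/q$, the roots $Z$ of $P$ are the eigenvalues of the $q$-step transfer matrix, by Floquet theory. Let $L^j(\theta)$ be the sums of exponents at phase $\theta$, and let $k^*$ be the vertex with $k_1^*=m_1$. Jensen's formula gives
\begin{equation}\label{eq:RL}
R(E;x,y)=\log|h_{k^*}|+k^*_2y+\int_\T\max_{0\le j\le2m_1}\bigl(L^j(\theta)+(m_1-j)x\bigr)\,d\theta.
\end{equation}
Let $p/q\to\Phi$. The average of $L^j(\theta)$ tends to the value $L^j$ at flux $\Phi$, by Theorem \ref{thm:AJS}(1). Moreover $\sup_\theta L^j(\theta)\le L^j+o(1)$, by the uniform growth bound at one fixed large time and submultiplicativity. So the limit exists and is given by \eqref{eq:RL} with the constants $L^j$. Property (1) follows from \eqref{eq:mahler} along a subsequence.

For (2), affinity in $x$ means that no exponent vanishes. Let $j$ be the number of positive exponents, which is the same for nearby $y$. Affinity in $y$ then says that $L^j$ is affine in $y$. Theorem \ref{thm:AJS}(2) provides an invariant splitting, which is trivial if $j\in\{0,2m_1\}$. By the uniform growth bound, one bundle is uniformly expanded and the other is uniformly contracted. Hence $(H^y-E)\psi=f$ has a unique solution in $\ell^2(\Z)$ for each $f\in\ell^2(\Z)$.

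At rational flux, $\tau$ is the average of the normalized matrix trace over $|z|=|w|=1$, which gives (3). The second formula passes to irrational $\Phi$ by continuity. It implies the first for $E\notin\R$, and then for all $E$, because both sides are subharmonic in $E$.
\end{proof}

By (3) and the finiteness of $R$, the measure $\nu_{h,\Phi}$ has no atoms. Thus $\Sigma_{h,\Phi}$ has no isolated points, and it is a Cantor set as soon as it contains no interval.

\begin{definition}
A \emph{window} is a triple $(I,y_0,\cU)$, consisting of a nondegenerate compact interval $I$, a number $y_0>0$, and an open ball $\cU$ with $\overline\cU\subset\R\times\cS$. We require that all three be given by rational data, and that $H^{y_0}-E$ be invertible for $E\in I$ and $(\Phi,h)\in\overline\cU$. The \emph{defect} of the window is
\[
F_{h,\Phi}(E)=R_{h,\Phi}(E;0,0)-R_{h,\Phi}(E;0,y_0)+y_0\,\partial_yR_{h,\Phi}(E;0,y_0),\qquad E\in I.
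\]
We write $I'$ for the middle half of $I$, and $I''$ for the middle half of $I'$.
\end{definition}

There are countably many windows. By Lemma \ref{lem:R}(3) the derivative $\partial_yR$ in this definition exists and is continuous in $(E,\Phi,h)$. It is an integer for irrational $\Phi$, so it is constant on $I\times\cU$. Convexity gives $F\ge0$. At rational flux, Jensen's formula in $W$ yields
\begin{equation}\label{eq:Frat}
F_{h,p/q}(E)=\frac1q\int_\T\ \sum_{1<|W|<e^{qy_0}}\log|W|\ d\xi ,
\end{equation}
where $W$ runs over the roots of $P$ at $z=\ee(\xi)$. These roots are symmetric under $W\mapsto1/\overline W$, since $P$ is real for $|z|=|w|=1$.

\begin{lemma}\label{lem:window}
If $\Phi$ is irrational and $\Sigma_{h,\Phi}$ contains an open interval $J$, then there is a window with $(\Phi,h)\in\cU$, $I\subset J$ and $F_{h,\Phi}=0$ on $I$.
\end{lemma}

\begin{proof}
Let $s(E)$ be the right derivative of $y\mapsto R(E;0,y)$ at $0$. It takes finitely many values, so we may choose $E_0\in J$ where it is minimal on $J$. By \eqref{eq:position}, the maximum in Lemma \ref{lem:R}(1) at $(E_0;0,y)$ is attained at one and the same unique $k$ for all small $y>0$. Take a small rational $y_0>0$. Then $H^{y_0}-E_0$ is invertible by Lemma \ref{lem:R}(2), and we obtain a window with $E_0\in I\subset J$ and $(\Phi,h)\in\cU$. For $E\in I$, the convex function $R(E;0,\cdot)$ has slope $s(E_0)$ at $y_0$ and slope $s(E)\ge s(E_0)$ at $0$. It is therefore affine on $[0,y_0]$.
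\end{proof}

\subsection{Regularity in the flux}

\begin{lemma}\label{lem:gevrey}
Let $\mu_\lambda$ be probability measures on a compact interval $K$, indexed by $\lambda$ in an open set $\cU\subset\R^D$. Suppose that for $n\geq1$ the $n$-th moment of $\mu_\lambda$ extends to an entire function of $\lambda$, bounded by $e^{Cn^2}$ on each bounded set. Then for $\varphi\in C^\infty(K)$ the function $\lambda\mapsto\int\varphi\,d\mu_\lambda$ is smooth. On compact subsets of $\cU$, its derivatives of order $j\ge1$ are bounded by
\[
C^j\bigl(j^{2j}\|\varphi\|_\infty+\|\varphi^{(2j+2)}\|_\infty\bigr),
\]
with $C$ independent of $\varphi$.
\end{lemma}

\begin{proof}
Let $g_n(\lambda)$ be the integral of the $n$-th Chebyshev polynomial of $K$ against $\mu_\lambda$. Then $|g_n|\le1$ on $\cU$, and $|g_n|\le e^{Cn^2}$ on bounded complex sets. The two-constants theorem on half discs gives $|g_n(\lambda+i\lambda')|\le e^{Cn^2|\lambda'|}$ for $\lambda$ in a compact subset of $\cU$ and small real $\lambda'$. Cauchy's estimate with radius $\min(c,j/n^2)$ now bounds the derivatives of $g_n$ of order $j$ by $(C(n^2+j))^j$.

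The Chebyshev coefficients $a_n$ of $\varphi$ satisfy $|a_n|\le2\|\varphi\|_\infty$. By Jackson's theorem \cite[Chapter 4]{Cheney} they also satisfy $|a_n|\le(C/n)^l\|\varphi^{(l)}\|_\infty$ for $n\ge2l\geq2$. Take $l=2j+2$, differentiate $\sum a_ng_n$ termwise, and split the sum at $n=2l$.
\end{proof}

A product of $n$ magnetic translations of bounded length equals $e^{\pi i\Phi a}T_k$ with $|a|\le Cn^2$. So on any window the lemma applies, with $\lambda=(\Phi,h)$, to the distributions of $H$ and of $(H^{y_0}-E)^*(H^{y_0}-E)$ with respect to $\tau$, uniformly in $E\in I$. For smooth $\chi$ supported in $I$, put
\[
f_\chi(\Phi,h)=\int\chi(E)F_{h,\Phi}(E)\,dE .
\]
Use Lemma \ref{lem:R}(3), with $\varphi=\chi*\log|\cdot|$ for the first operator and $\varphi=\log$ for the second. We find, on compact subsets of $\cU$,
\begin{equation}\label{eq:fchi}
|\partial^\beta f_\chi|\le C^j\bigl(j^{2j}\|\chi\|_\infty+\|\chi^{(2j+2)}\|_\infty\bigr),\qquad|\beta|=j\ge1 .
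\end{equation}

A function belongs to the Gevrey class $G^s$, $s>1$, if its derivatives of order $j\geq1$ are locally bounded by $C^jj^{sj}$. This class contains cutoff functions. It is closed under differentiation and composition, and the implicit function theorem holds in it \cite{Komatsu}. A function is \emph{flat} at a point if it vanishes there with all its derivatives.

\begin{lemma}\label{lem:select}
Let $f$ be a real $G^s$ function on an open subset of $\R^d\times\R^D$. There is a set $\cN(f)\subset\R^d$ of Hausdorff dimension at most $d-1$ with the following property. If $f(\Phi_0,h_0)=0$ and $\Phi_0\notin\cN(f)$, then there is a smooth map $h(\cdot)$ near $\Phi_0$ with $h(\Phi_0)=h_0$ and
\[
|f(\Phi,h(\Phi))|\le C\exp\bigl(-c|\Phi-\Phi_0|^{-1/(s-1)}\bigr).
\]
\end{lemma}

\begin{proof}
At a zero where $f$ is not flat, some derivative $\partial^\beta f$ vanishes and has nonzero gradient. These zeros thus lie on countably many $G^s$ hypersurfaces. Repeat the argument in charts of these hypersurfaces. By induction on the dimension we obtain countably many $G^s$ submanifolds $Y_i$ such that every zero of $f$ is a flat point of some $f|_{Y_i}$.

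Let $\cN(f)$ be the set of critical values of the projections $Y_i\to\R^d$. For a $C^\infty$ map, the image of the set where the rank is at most $d-1$ has Hausdorff dimension at most $d-1$ \cite[3.4.3]{Federer}. If $\Phi_0\notin\cN(f)$, the relevant $Y_i$ contains a $G^s$ graph $h(\cdot)$ through $(\Phi_0,h_0)$. Then $f(\Phi,h(\Phi))$ is $G^s$ and flat at $\Phi_0$. Taylor's formula bounds it by $(Cj^{s-1}|\Phi-\Phi_0|)^j$ for every $j$, and we optimize in $j$.
\end{proof}

\subsection{Rational approximants}

\begin{lemma}\label{lem:approx}
Let $\Phi_0$ be irrational and $K\geq1$ an integer. Let finitely many pairs $(A,B)\in\C^2$ be given, each of which is either not in $\Q^2$ or has $A=0$ and $B\notin\Z$. Then there are infinitely many reduced fractions $p/q$ with
\[
|\Phi_0-p/q|\le Cq^{-2},\qquad\gcd(q,K)=1,\qquad\dist(Ap+Bq,\Z)\ge c/q\quad\text{for all given pairs.}
\]
\end{lemma}

\begin{proof}
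The rational pairs are handled by multiplying $K$ by the denominators of their $B$. Let $n$ be the number of remaining pairs. Take consecutive convergents $p'/q'$ and $p''/q''$ of $\Phi_0$, with $q'<q''$. Let $a$ be the product of the primes that divide $K$ but not $q''$, and put
\[
(p_t,q_t)=(p'',q'')+(a+tK)(p',q'),\qquad0\le t\le n .
\]
These fractions are reduced and $q_t$ is coprime to $K$. Also $q''\le q_t\le Cq''$ and $|q_t\Phi_0-p_t|\le C/q''$.

For $t\ne t'$, the integer $N=p_tq_{t'}-p_{t'}q_t=\pm(t-t')K$ is nonzero and bounded. With $\ell_t=Ap_t+Bq_t$ we have
\[
NA=q_{t'}\ell_t-q_t\ell_{t'},\qquad NB=p_t\ell_{t'}-p_{t'}\ell_t.
\]
One of $NA$, $NB$ has distance at least $c$ from $\Z$. So one of $\ell_t$, $\ell_{t'}$ has distance at least $c/q''$ from $\Z$. Each pair thus excludes at most one of the $n+1$ values of $t$.
\end{proof}

Call $\Phi\in\R^d$ \emph{Diophantine} if $\dist(k\cdot\Phi,\Z)\ge c|k|^{-C}$ for some $c,C>0$ and all $k\in\Z^d\setminus\{0\}$. The other vectors form a set of Hausdorff dimension $d-1$.

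For irrational $\Phi_0$ and an edge $\Gamma$, let $N_\Gamma$ be the largest continued fraction denominator of $b_\Gamma\Phi_0$ not exceeding $\sqrt q$. Put $\omega(q)=\sqrt q+\max_\Gamma q\log N_\Gamma/N_\Gamma$. Then
\begin{equation}\label{eq:omega}
\omega(q)=o(q),\qquad\text{and}\qquad\omega(q)\le Cq^{1-c}\ \text{ if $\Phi_0$ is Diophantine.}
\end{equation}

\begin{lemma}\label{lem:products}
Let $|\Phi_0-p/q|\le Cq^{-2}$ with $q$ large, and let $|t|\le1$. The product of $|1-t\,\ee(jb_\Gamma p/q)|$ over at most $q$ consecutive integers $j$ is at most $e^{C\omega(q)}$.
\end{lemma}

\begin{proof}
Let $N=N_\Gamma$. The function $\max(\log|1-t\,\ee(x)|,-\log N)$ has mean at most $C/N$, variation at most $C\log N$, and Lipschitz constant at most $CN$. By the Denjoy--Koksma inequality, its sum over $N$ consecutive points of an orbit of the rotation by $b_\Gamma\Phi_0$ is at most $C\log N$. Replacing $\Phi_0$ by $p/q$ changes such a sum by at most $CN^3/q^2\le C$. Now split the range of $j$ into at most $q/N$ blocks of length $N$ and fewer than $N$ further terms.
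\end{proof}

\section{Proofs}

Let $\Phi_0$ be irrational and $h_0\in\cS$. We call a sequence $(p/q,h)\to(\Phi_0,h_0)$ in $\Q\times\cS$ \emph{admissible} if $|\Phi_0-p/q|\le Cq^{-2}$ and, for every edge $\Gamma$,
\begin{equation}\label{eq:adm}
\gcd(q,b_\Gamma)=1,\qquad|(r/r')^q-1|\ge c/q\quad\text{for distinct roots $r,r'$ of }\pi_\Gamma .
\end{equation}
Multiple roots are allowed. Theorems \ref{thm:main} and \ref{thm:uniform} rest on the following bound, which we prove in Section \ref{sec:lower}.

\begin{prop}\label{prop:lower}
Let $(I,y_0,\cU)$ be a window with $(\Phi_0,h_0)\in\cU$, $\Phi_0$ irrational and $I\subset\Sigma_{h_0,\Phi_0}$. Along any admissible sequence, for large $q$,
\[
\int_{I'}F_{h,p/q}(E)\,dE\ge e^{-Cq\,\omega(q)} .
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $h$. To each window associate the set of irrational $\Phi$ such that $(\Phi,h)\in\cU$, $I\subset\Sigma_{h,\Phi}$ and $F_{h,\Phi}=0$ on $I$. By Lemma \ref{lem:window}, these countably many sets contain every irrational flux at which the spectrum is not a Cantor set. It suffices to show that each of them consists of isolated points.

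Suppose that $\Phi_0$ is a non-isolated point of one of them. Then $f_\chi(\cdot,h)$ is flat at $\Phi_0$ for every $\chi$. For each $j$ there is a smooth $\chi$, supported in $I$, with
\[
0\le\chi\le1,\qquad\chi=1\text{ on }I',\qquad\|\chi^{(2j+2)}\|_\infty\le(Cj)^{2j+2}.
\]
This is Ehrenpreis' cutoff, obtained by convolving an indicator function with $2j+2$ bump functions of width $c/j$. Since $F\ge0$, Taylor's formula and \eqref{eq:fchi} give, for $\Phi$ near $\Phi_0$,
\[
\int_{I'}F_{h,\Phi}\,dE\le f_\chi(\Phi,h)\le\frac{C^jj^{2j}}{j!}|\Phi-\Phi_0|^j\le\bigl(C_1j|\Phi-\Phi_0|\bigr)^j .
\]
Taking for $j$ the integer part of $(eC_1|\Phi-\Phi_0|)^{-1}$, we obtain
\begin{equation}\label{eq:upper}
\int_{I'}F_{h,\Phi}\,dE\le e^{-c/|\Phi-\Phi_0|}.
\end{equation}

Write each quotient of two distinct roots of an edge polynomial as $\ee(B)$, with $B\in\C\setminus\Z$. Apply Lemma \ref{lem:approx} to the pairs $(0,B)$ and to $K=\prod_\Gamma|b_\Gamma|$. This gives an admissible sequence $(p/q,h)$. Along it, \eqref{eq:upper} and Proposition \ref{prop:lower} yield $cq^2\le Cq\,\omega(q)$, which contradicts \eqref{eq:omega}. \qed

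\subsection{Proof of Theorem \ref{thm:uniform}}

For each polygon, each window and each rational $\sigma>1$, choose a cutoff $\chi\ge0$ in $G^\sigma$ that is supported in $I$ and equals $1$ on $I'$. By \eqref{eq:fchi}, $f_\chi\in G^{2\sigma}(\cU)$. Let $\cN$ be the union of the sets $\cN(f_\chi)$ from Lemma \ref{lem:select} and the set of non-Diophantine numbers. It has Hausdorff dimension zero.

Suppose that $\Phi_0\notin\cN$, that $h_0$ is $\Phi_0$-nonresonant, and that $\Sigma_{h_0,\Phi_0}$ contains an interval. Take the window from Lemma \ref{lem:window}. By \eqref{eq:omega} we can choose $\sigma$ so close to $1$ that $q\,\omega(q)=o(q^{2/(2\sigma-1)})$. Lemma \ref{lem:select} gives a smooth curve $h(\Phi)$ through $h_0$ with
\begin{equation}\label{eq:upper2}
\int_{I'}F_{h(\Phi),\Phi}\,dE\le C\exp\bigl(-c|\Phi-\Phi_0|^{-1/(2\sigma-1)}\bigr).
\end{equation}

The roots of the edge polynomials are simple, so they depend smoothly on $\Phi$ along this curve. Write a quotient of two distinct roots as $\ee(\varphi(\Phi))$. Put $A=\varphi'(\Phi_0)$ and $B=\varphi(\Phi_0)-A\Phi_0$. If $(A,B)\in\Q^2$, then nonresonance gives $A=0$, and $B\notin\Z$ because the roots differ. So Lemma \ref{lem:approx} applies to these pairs. Its fractions satisfy $q\varphi(p/q)=Ap+Bq+O(q^{-3})$, and hence $(p/q,h(p/q))$ is admissible. Now \eqref{eq:upper2} contradicts Proposition \ref{prop:lower}. \qed

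\subsection{Proof of Theorem \ref{thm:multi} and Corollary \ref{cor:Zd}}

Here the Lyapunov exponent takes the place of the defect. Let $v$ range over the real trigonometric polynomials with a given Fourier support, not contained in $\{0\}$. Let $\nu_{v,\Phi}$ be the density of states of \eqref{eq:multi}, averaged over $\theta$. By the Thouless formula,
\[
0\le L_{v,\Phi}(E)=\int\log|E-E'|\,d\nu_{v,\Phi}(E').
\]
The $n$-th moment of $\nu_{v,\Phi}$ is the average of at most $3^n$ products, each with at most $n$ factors $v(\theta+l\Phi)$, $|l|\le n$. So Lemma \ref{lem:gevrey} applies.

For each interval $I$ with rational endpoints and each rational $\sigma>1$, choose a cutoff $\chi\in G^\sigma$ as in the previous proof. Then $f_\chi(\Phi,v)=\int\chi L_{v,\Phi}\,dE$ is in $G^{2\sigma}$. Let $\cN_d$ be the union of all the sets $\cN(f_\chi)$ and the non-Diophantine vectors.

Suppose that $\Phi_0\notin\cN_d$ and $L_{v_0,\Phi_0}=0$ on $I$. Then $I$ lies in the spectrum. There are infinitely many primes $q$, with vectors $p\in\Z^d$, such that
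\begin{equation}\label{eq:primes}
|\Phi_0-p/q|\le q^{-1-c}.
\end{equation}
Indeed, for $0<|k|\le Q^c$ the number $k\cdot\Phi_0$ has a continued fraction denominator between $Q^c$ and $Q^{1/2}$. Vinogradov's estimate \cite[Chapter 25]{Davenport} therefore bounds the sum of $\ee(q\,k\cdot\Phi_0)$ over primes $q\le Q$ by $CQ^{1-c}$. The Erd\H os--Tur\'an--Koksma inequality then gives \eqref{eq:primes}.

Choose $\sigma$ close to $1$. By Lemma \ref{lem:select} and \eqref{eq:primes} there are $v\to v_0$ along these primes with
\begin{equation}\label{eq:upper3}
\int_{I'}L_{v,p/q}\,dE\le\exp(-q^{1+c}).
\end{equation}
We show that this is impossible.

Let $E_1(\theta)\le\dots\le E_q(\theta)$ be the eigenvalues of \eqref{eq:multi}, at frequency $p/q$, on $q$-periodic sequences. The discriminant $D(\theta)=\prod_{i<j}(E_i-E_j)^2$ is a polynomial in the numbers $v_l=v(\theta+lp/q)$, $0\le l<q$. Its part of top degree is $\prod_{l<l'}(v_l-v_{l'})^2$. Let $k$ be an extreme point of the convex hull of the Fourier support of $v$. For large $q$, the number $\zeta=\ee(k\cdot p/q)$ is a primitive $q$-th root of unity. So the Fourier coefficient of $D$ at $q(q-1)k$ has modulus
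\[
|\hat v(k)|^{q(q-1)}\prod_{l<l'}|\zeta^l-\zeta^{l'}|^2=|\hat v(k)|^{q(q-1)}q^q .
\]
Hence $D(\theta_*)\ge e^{-Cq^2}$ for some $\theta_*$.

The normalized counting measures of the $E_i(\theta_*)$ converge to $\nu_{v_0,\Phi_0}$. To see this, note that each of their moments is the orbit average of a trigonometric polynomial of bounded degree, and for large $q$ this equals its average over $\T^d$. Thus at least $cq$ of the $E_i(\theta_*)$ lie in $I''$.

Every second interval between consecutive periodic eigenvalues is a spectral gap of $H_{\theta_*}$, so $I''$ contains at least $cq$ such gaps. All factors of $D$ are bounded. Therefore one of these gaps has length $g\ge e^{-Cq}$. For $|\theta-\theta_*|\le cg$, its middle half has distance at least $g/8$ from the spectrum of $H_\theta$. There the Lyapunov exponent of $H_\theta$ is at least $cg$, by the Combes--Thomas estimate. Consequently
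\[
\int_{I'}L_{v,p/q}\,dE\ge cg^{d+2}\ge e^{-Cq},
\]
which contradicts \eqref{eq:upper3}. This proves Theorem \ref{thm:multi}.

For a Diophantine frequency and a sufficiently small analytic potential, the Lyapunov exponent vanishes on the whole spectrum \cite{Eliasson,HA}. The spectrum has no isolated points, so Corollary \ref{cor:Zd}(1) follows. By Aubry--Andr\'e duality, the spectrum in part (2) is $\lambda$ times the spectrum of \eqref{eq:multi} with potential $2\lambda^{-1}\sum_j\cos2\pi\theta_j$. This gives part (2). \qed

\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

By \eqref{eq:Frat}, we need roots $W$ that lie slightly off the unit circle. Such roots appear just above the maximum of a band, provided that the band is separated from its neighbours there. We measure the separation by the adjugate matrix: $\|\adj X\|$ is the product of all singular values of $X$ except the smallest. We first bound it from below for large complex quasimomenta, and then return to real ones.

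Throughout, $q$ is large, $\omega=\omega(q)\ge\sqrt q$, and $\langle z\rangle=\max(|z|,|z|^{-1})$.

\begin{lemma}\label{lem:infinity}
There is $C_0$ such that $\|\adj(E-M(z,w))\|\ge1$ for all $E\in\C$ and $w\in\C^*$ whenever $|z|\ge e^{C_0\omega}$.
\end{lemma}

\begin{proof}
Let $\eta=(\log|z|,\log|w|)$ and $\ell=\max_{k\in\Delta}k\cdot\eta$, so that $\ell\ge c|\eta|$. By compactness of the set of directions, there is $c>0$ such that the lattice points of $\Delta$ with $k\cdot\eta\ge\ell-c|\eta|$ always lie on one edge $\Gamma$. Let $M_\Gamma$ be the part of $M$ supported on $\Gamma$. Then
\begin{equation}\label{eq:edgeapprox}
\|M-M_\Gamma\|\le Ce^{\ell-c|\eta|}.
\end{equation}
In the notation of \eqref{eq:edge}, the relations \eqref{eq:weyl} give
\[
M_\Gamma=z^{k_1}w^{k_2}\,t_k\,\pi_\Gamma\bigl(e^{-\pi ib_\Gamma p/q}z^{u_1}w^{u_2}\,t_u\bigr),\qquad t_kt_u=\zeta\,t_ut_k,\qquad\zeta=\ee(b_\Gamma p/q).
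\]
By \eqref{eq:adm}, $\zeta$ is a primitive $q$-th root of unity. So $t_k$ and $t_u$ both have $q$ equally spaced eigenvalues, and $t_k$ permutes the eigenlines of $t_u$ cyclically. In an orthonormal eigenbasis of $t_u$ we therefore have $M_\Gamma=\rho S$, where $ce^\ell\le\rho\le Ce^\ell$ and $S$ is a cyclic shift with weights of modulus
\[
a_j=\prod_r\frac{|x\zeta^{-j}-r|}{\max(|x|,|r|)}=\prod_r|1-s_r\zeta^j|,\qquad j\in\Z/q\Z .
\]
Here $x\in\C^*$, $|s_r|\le1$, and $r$ runs over the roots of $\pi_\Gamma$ with multiplicity.

For a given $r$, the product of its factors over all $j$ is $|x^q-r^q|/\max(|x|,|r|)^q$. By \eqref{eq:adm} this is at least $c/q$, except possibly for one value $r_0$ of $r$. Choose $j_0$ such that $s=s_{r_0}\zeta^{j_0}$ has $|\arg s|\le\pi/q$. Then
\[
|1-s^q|\ge\max\bigl(1-|s|,\ |\arg s|/\pi\bigr)\ge c|1-s|.
\]
So the factors of $r_0$ with $j\ne j_0$ have product $|1+s+\dots+s^{q-1}|\ge c$. Altogether $\prod_{j\ne j_0}a_j\ge q^{-C}$.

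By Lemma \ref{lem:products}, every product of consecutive $a_j$ is at most $e^{C\omega}$. If such a product avoids $j_0$, it is also at least $e^{-C\omega}$, since the remaining indices other than $j_0$ form at most two runs. Hence a diagonal matrix $G$ with $\|G\|\|G^{-1}\|\le e^{C\omega}$ conjugates $S$ to a cyclic shift whose weights equal $1$ for $j\neq j_0$.

Replace the weight at $j_0$ by a unimodular number. This change has rank at most one, and it produces a unitary matrix with equally spaced eigenvalues. By the choice of the new weight we can keep them at distance at least $1/q$ from $E/\rho$. Undo the conjugation and use \eqref{eq:edgeapprox}. It follows that $E-M$ differs by rank at most one from a matrix whose singular values are all at least
\[
e^\ell\bigl(e^{-C\omega}-Ce^{-c|\eta|}\bigr).
\]
This exceeds $1$ if $|\eta|\ge C_0\omega$ with $C_0$ large. Then at most one singular value of $E-M$ is smaller than $1$.
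\end{proof}

\begin{lemma}\label{lem:critical}
If $P(E,z,w)=0$, then $\langle w\rangle\le(q\langle z\rangle)^C(1+|E|)$. If also $\partial_wP(E,z,w)=0$, then $|E|\le(q\langle z\rangle)^C$.
\end{lemma}

\begin{proof}
Let $k$ be the vertex with $k_2=m_2$, and let $w_0=(q\langle z\rangle)^C$ with $C$ large. For $|w|\ge w_0$ we have $M=h_kz^{k_1}w^{m_2}(t_k+B(w))$ with $\|B\|\le q^{-2}$. We saw that the unitary $t_k$ has $q$ equally spaced eigenvalues. So the eigenvalues of $M$ are simple and of the form $h_kz^{k_1}w^{m_2}\mu_i(w)$, where $\mu_i$ is holomorphic and within $q^{-2}$ of a unimodular constant.

Cauchy's estimate gives $|w\mu_i'|\le2q^{-2}$ for $|w|\ge2w_0$. In this region the eigenvalues thus have nonzero derivative, and all zeros of $P$ in $w$ are simple. The opposite vertex gives the same conclusions for small $|w|$. The first claim follows from the form of the eigenvalues. At a multiple zero we have $\langle w\rangle\le2w_0$, and $|E|\le\|M\|$ gives the second.
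\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
\emph{Step 1: A subharmonic function.}
Let $D(E,z)$ be the discriminant of $W^{m_2}P$ as a polynomial in $W$. It is a polynomial in $E$ of degree at most $Cq$, whose coefficients are Laurent polynomials in $z$. By Lemma \ref{lem:critical}, its zeros in $E$ are bounded locally uniformly in $z\in\C^*$. Its leading coefficient therefore does not vanish on $\C^*$. Define
\[
u(z)=\sum_{E:\,D(E,z)=0}\ \ \sum_{W:\,P(E,z,W^{1/q})=0}\log\bigl\|\adj\bigl(E-M(z,W^{1/q})\bigr)\bigr\| ,
\]
counting roots with multiplicity. The norm does not depend on the choice of $W^{1/q}$. The function $e^u$ is continuous on $\C^*$, and outside a finite set all the roots are locally holomorphic in $z$. By Lemma \ref{lem:infinity}, $u\ge0$ for $|z|\ge e^{C_0\omega}$. Thus $u$ is subharmonic on $\C^*$.

The sum has at most $Cq$ terms. By Lemma \ref{lem:critical}, each is at most $Cq\log(q\langle z\rangle)$. The mean of $u$ over $|z|=e^x$ is therefore a convex function of $x$ that is bounded above by $Cq^2(\log q+|x|)$, so its slope is at most $Cq^2$. It is nonnegative at $x=C_0\omega$, and hence at least $-Cq^2\omega$ at $x=0$. Since $u\le Cq^2\log q$ on the unit circle, we conclude that
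\begin{equation}\label{eq:ulower}
u(\ee(\xi))\ge-Cq^2\omega\quad\text{on a set of $\xi\in\T$ of measure at least }1/2 .
\end{equation}
Fix such a $\xi$, and put $z=\ee(\xi)$.

\smallskip
\emph{Step 2: An isolated band maximum.}
On the torus $|z|=|w|=1$ the matrix $M$ is Hermitian. Its ordered eigenvalues are Lipschitz with constant $C$, and they are invariant under multiplication of $z$ or $w$ by $q$-th roots of unity. So each of them varies by at most $C/q$. The interior of $I''$ has positive $\nu_{h_0,\Phi_0}$-measure, and $\nu_{h,p/q}\to\nu_{h_0,\Phi_0}$ weakly. Hence at least $cq$ of the ordered eigenvalues $E_i(\theta)$ of $M(z,\ee(\theta))$ stay within $C/q$ of $I''$.

Consider their maxima over $\theta\in\R$. In $P=\prod_i(E-E_i(\theta))$ every vanishing factor vanishes at least to first order, and there are only $2m_2$ roots $W$. So at most $2m_2$ eigenvalues share the same maximal value, and there are at least $cq$ distinct maximal values.

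Each maximal value $E_*=E_i(\theta_*)$ is a zero of $D(\cdot,z)$. Indeed, either two factors of $P$ vanish at $(E_*,\theta_*)$, or $E_i$ is simple at $\theta_*$ and has zero derivative there. The maxima thus contribute at least $cq$ terms to $u(z)$. The other terms sum to at most $Cq^2\log q$. By \eqref{eq:ulower}, one of the maxima satisfies
\[
\prod_{j\ne i}|E_*-E_j(\theta_*)|=\bigl\|\adj\bigl(E_*-M(z,\ee(\theta_*))\bigr)\bigr\|\ge e^{-Cq\omega}.
\]
All factors are bounded by $C$. So, after enlarging $C$, every other eigenvalue at $\theta_*$ has distance at least $g=e^{-Cq\omega}$ from $E_*$.

\smallskip
\emph{Step 3: Roots off the unit circle.}
On a complex disc $|\theta-\theta_*|\le c_1g$, the matrix $M(z,\ee(\theta))$ differs from its value at $\theta_*$ by at most $g/4$. Therefore $E_i$ extends holomorphically to this disc, with $|E_i-E_*|\le g/4$. On the disc of half the radius we have $|E_i'|\le C$.

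The disc contains at most $2m_2$ zeros of $P(E_*,z,\ee(\cdot))$. Choose a circle around $\theta_*$, of radius at most $c_1g/2$, that has distance at least $cg$ from all of them. Factor $P$ as a polynomial in $W$ and use \eqref{eq:P} for its leading coefficient. This gives $|P|\ge C^{-q}g^{2m_2}$ on the circle. The other eigenvalues are bounded there, so on the circle
\[
|E_i(\theta)-E_*|\ge\kappa,\qquad\kappa:=e^{-C_2q\omega},
\]
for a suitable large constant $C_2$.

Let $E\in(E_*+\kappa/2,E_*+\kappa)$. This interval lies in $I'$. By Rouch\'e's theorem there is a point $\theta$ inside the circle with $E_i(\theta)=E$. Since $E_i(\operatorname{Re}\theta)\le E_*$, we have $|\operatorname{Im}\theta|\ge c\kappa$. Thus $W=\ee(q\theta)$ or $1/\overline W$ is a root that enters the sum in \eqref{eq:Frat}, and it contributes at least $cq\kappa$. Integrate over these $E$ and over the $\xi$ from \eqref{eq:ulower}. We obtain
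\[
\int_{I'}F_{h,p/q}(E)\,dE\ge c\kappa^2\ge e^{-Cq\omega}.\qedhere
\]
\end{proof}

\end{document}
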